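\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathbf{f}}

\begin{document}
\title[Sharpness for Gaussian fields with a spectral density]{Sharpness of the phase transition for excursion sets of Gaussian fields with a spectral density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the excursion sets $\{f\ge\ell\}$ of a stationary Gaussian field on $\R^d$, $d\ge2$. We prove that their percolation transition is sharp whenever the spectral measure has a density satisfying a logarithmic regularity condition: at every level above the critical level $\ell_c$, connection probabilities decay faster than any polynomial. For short-range and band-limited fields the decay is exponential. Earlier results in $d\ge3$ required positivity of correlations or a decomposition into finite-range fields. We require neither, and we allow $f$ to be replaced by any Lipschitz function of several independent copies of $f$. As an application we show, for smooth fields with spectral density bounded below near the origin, that the mean number of components per unit volume is infinitely differentiable outside $[-\ell_c,\ell_c]$.
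\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Let $f$ be a continuous stationary centred Gaussian field on $\R^d$, $d\ge2$, with unit variance and covariance kernel $K(x)=\E[f(0)f(x)]$. Two questions about the components of the excursion set $\{f\ge\ell\}$ have been studied side by side: how many lie in the cube $\Lambda_R=[-R,R]^d$, and how large they are.

Their number obeys a law of large numbers \cite{ns16} and, if correlations decay quickly, a central limit theorem \cite{bmm24}. Finer results on this number, such as the rates of convergence and moment bounds in \cite{mca26}, take as a hypothesis that large components are rare. This leads to the second question, which is the subject of this paper.

For an integer $n\ge2$, let $\theta_n(\ell)$ be the probability that a connected subset of $\{f\ge\ell\}$ meets both $\Lambda_1$ and $\partial\Lambda_n$. Set
\begin{equation}\label{e:lc}
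\theta(\ell)=\lim_{n\to\infty}\theta_n(\ell)\qquad\text{and}\qquad \ell_c=\inf\{\ell:\theta(\ell)=0\}.
\end{equation}
The definition of $\ell_c$ gives no rate for the convergence $\theta_n(\ell)\to0$ when $\ell>\ell_c$. The phase transition is called \emph{sharp} if this convergence is fast at every such level, so that there is no intermediate phase in which components are bounded but have heavy tails.

\subsection{Existing results on the phase transition}

For Bernoulli percolation, sharpness is due to Menshikov \cite{men86} and Aizenman and Barsky \cite{ab87}. Duminil-Copin, Raoufi and Tassion \cite{drt19} gave a proof based on the OSSS inequality for decision trees \cite{osss05}, and extended it to monotonic measures.

In the plane, sharpness was proven for the Bargmann--Fock field $K(x)=e^{-|x|^2/2}$ in \cite{rv20}, and for a class of positively correlated fields in \cite{mv20}. The identity $\ell_c=0$ was extended to symmetric fields without positive correlations in \cite{mrv23}. These arguments depend on planar duality.

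In $d\ge3$ the known results are of two kinds. Those of the first kind use positivity. Duminil-Copin, Goswami, Rodriguez and Severo \cite{dgrs23} treated the discrete Gaussian free field, and Severo \cite{sev22} treated smooth fields which satisfy positivity and symmetry conditions and whose correlations decay with exponent greater than $d$.

Those of the second kind use finite-range structure. Dewan and Muirhead \cite{dm23} treated fields with a finite range of dependence. Muirhead \cite{mui24} treated a class of strongly correlated fields which are sums of independent finite-range fields. This is the closest result to ours. However, a real-analytic field has no non-trivial independent summand of finite range.

Several of the standard models therefore fall outside both groups of results. They include the band-limited waves of Sarnak and Wigman \cite{sw19}, the Cauchy fields $K(x)=(1+|x|^2)^{-\alpha/2}$ with $\alpha\le d$, and analytic fields whose covariance changes sign.

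\subsection{Sharpness of the phase transition}

We assume that $f$ has a spectral density $\rho$, that is, $K(x)=\int e^{i\xi\cdot x}\rho(\xi)\,d\xi$. For $L\ge2$ define
\[
\rho_L(\xi)=\ind_{|\xi|\le L}\,\min\Big\{L,\ \operatorname*{ess\,inf}_{|\xi'-\xi|<1/L}\rho(\xi')\Big\}
\qquad\text{and}\qquad \omega(L)=\int_{\R^d}(\rho-\rho_L)\,d\xi .
\]
Thus $\omega(L)$ is the spectral mass that is lost when $\rho$ is approximated from below at resolution $L$.

\begin{assumption}\label{a:main}
There exist $\gamma>2$ and $C>0$ such that $\omega(L)\le C(\log L)^{-\gamma}$ for all $L\ge2$.
\end{assumption}

If $\omega(L)\le CL^{-c}$ for some $c>0$, we say that $f$ is \emph{polynomially regular}. As we check in Appendix~\ref{s:app}, a $C^1$-smooth field is polynomially regular in each of the following cases:
\begin{enumerate}
\item $|K(x)|\le C(1+|x|)^{-\beta}$ for some $\beta>d$, which includes every field considered in the central limit theorem of \cite{bmm24};
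\item $f$ is band-limited, with $\rho$ proportional to the indicator of $\{\alpha\le|\xi|\le1\}$, $0\le\alpha<1$;
\item $f$ is a Cauchy field with any exponent $\alpha>0$.
\end{enumerate}

Our proof does not use monotonicity in $f$, so we work in a more general setting. Fix $m\ge1$ and a $1$-Lipschitz function $\Phi:\R^m\to\R$. Let $\ff$ be a vector of $m$ independent copies of $f$, and define $\theta_n$, $\theta$ and $\ell_c$ as above with $\{\Phi(\ff)\ge\ell\}$ in place of $\{f\ge\ell\}$. The usual excursion sets correspond to $m=1$ and $\Phi(t)=t$. Other choices give the two-sided sets $\{|f|\ge\ell\}$, the thickened nodal sets $\{|f|\le\ell\}$, and the sublevel sets of the modulus of a complex Gaussian field.

Our main result is the following.

\begin{theorem}[Sharpness]\label{t:sharp}
Suppose Assumption \ref{a:main} holds. Then $\ell_c$ is finite, and for every $\ell>\ell_c$ there is a $c>0$ such that, for all large $n$,
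\[
\theta_n(\ell)\le\exp\big(-c(\log n)^{\gamma/2}\big).
\]
If $f$ is polynomially regular, the bound improves to $\theta_n(\ell)\le\exp(-n^c)$. In that case there is also a $c'>0$ such that $\theta(\ell)\ge c'(\ell_c-\ell)^{1/c'}$ for $\ell\in[\ell_c-1,\ell_c]$.
\end{theorem}

For strongly correlated fields the decay need not be exponential; see \cite{ms24}, where precise rates are obtained at levels at which annulus crossings are already known to be unlikely. Theorem \ref{t:sharp} shows that every $\ell>\ell_c$ is such a level. When the low frequencies are not singular, we obtain exponential decay, and for the volume as well as the diameter.

\begin{theorem}[Exponential decay]\label{t:exp}
Suppose Assumption \ref{a:main} holds and that, for some $\beta>d$ and $C>0$, either
\[
|K(x)|\le C(1+|x|)^{-\beta}\ \text{ for all }x,\qquad\text{or}\qquad \rho(\xi)\le C(1+|\xi|)^{-\beta}\ \text{ for a.e. }\xi .
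\]
Let $\ell>\ell_c$, and let $\mathcal C$ be the union of the components of $\{\Phi(\ff)\ge\ell\}$ which meet $\Lambda_1$. Then there is a $c>0$ such that, for all large $n$,
\[
\P\big(\mathcal C\text{ meets at least $n$ of the cubes }z+[0,1]^d,\ z\in\Z^d\big)\le e^{-cn}.
\]
\end{theorem}

This applies to band-limited waves, even though their covariance is not integrable.

Let us describe the proof of Theorem \ref{t:sharp}. It is enough to show that, if $\theta_j(\ell)$ is small on average over $j\le n$, then $\theta_n$ decreases by a fixed factor when $\ell$ is raised slightly. Suppose that it does not. Then the connection event has small Gaussian perimeter, and so it is stable under a little noise. We deduce that the event is almost independent of two things: a summand of the field with small variance, and the rare large values of the underlying white noise. These are exactly what prevents a local exploration of the field. We may therefore give them to the exploration algorithm at no cost. What remains is bounded and has essentially finite range, so the OSSS inequality applies and gives a contradiction.

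The use of the OSSS inequality follows \cite{drt19}, and in the Gaussian setting \cite{mv20,dm23,mui24}. Threshold functionals were used in a related way in \cite{mrv23}, and the link between perimeter and noise stability is classical \cite{pis86,led94}. The new step is Lemma \ref{l:bounded}, together with the way it is combined with the OSSS inequality.

\begin{remark}
Two problems are not settled here. Our method does not apply to singular spectral measures, and in particular not to monochromatic waves. Nor do we bound the size of the bounded components throughout the supercritical phase in $d\ge3$, as is done for the free field in \cite{dgrs23}.
\end{remark}

\subsection{Application to the component count}

We return to $m=1$ and $\Phi(t)=t$. Let $N_{\mathrm{ES}}(R,\ell)$ and $N_{\mathrm{LS}}(R,\ell)$ be the numbers of components of $\{f\ge\ell\}$ and of $\{f=\ell\}$ in the interior of $\Lambda_R$. For $\star\in\{\mathrm{ES},\mathrm{LS}\}$, let
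\[
\mu_\star(\ell)=\lim_{R\to\infty}(2R)^{-d}\,\E[N_\star(R,\ell)]
\]
be the Nazarov--Sodin constant \cite{ns16}. It is known to be continuously differentiable in $\ell$ for a class of planar fields \cite{bmm20}. Sharpness gives much more away from the critical window.

\begin{theorem}[Smoothness of the component density]\label{t:count}
Suppose Assumption \ref{a:main} holds and $f$ is $C^4$-smooth. Let $\star\in\{\mathrm{ES},\mathrm{LS}\}$.
\begin{enumerate}
\item If $|\ell|>\ell_c$, there is a polynomial $P_\ell$ of degree at most $d$ such that, for every $k$,
\[
\E[N_\star(R,\ell)]=P_\ell(R)+O(R^{-k})\qquad\text{as }R\to\infty .
\]
\item If in addition $\rho$ is bounded away from zero near the origin, then $\mu_\star$ is $C^\infty$ on $\{|\ell|>\ell_c\}$.
\end{enumerate}
\end{theorem}

For the planar fields of \cite{mrv23} one has $\ell_c=0$, and then only the nodal level is excluded.

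\subsection{Outline of the paper}
In Section \ref{s:stab} we study the stability of the connection threshold under resampling. In Section \ref{s:sharp} we prove Theorems \ref{t:sharp} and \ref{t:exp}, and in Section \ref{s:count} we prove Theorem \ref{t:count}. The appendix verifies the examples above. Constants $c,C>0$ may change from line to line.

\section{Stability of the connection threshold}\label{s:stab}

In this section we show that, unless $\theta_n$ varies quickly with the level, the connection event is nearly determined by a family of independent \emph{bounded} variables.

\subsection{The threshold}
For $n\ge2$ and a continuous $h:\Lambda_n\to\R^m$, define
\[
T_n(h)=\sup_{\pi}\,\min_{x\in\pi}\Phi(h(x)),
\]
where $\pi$ ranges over continuous paths in $\Lambda_n$ from $\Lambda_1$ to $\partial\Lambda_n$. Since $\Phi$ is $1$-Lipschitz,
\begin{equation}\label{e:lip}
|T_n(h)-T_n(h')|\le\sup_{\Lambda_n}|h-h'| .
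\end{equation}
We have $\theta_n(\ell)=\P(T_n(\ff)\ge\ell)$. Indeed, a connected subset of $\{\Phi(\ff)\ge\ell\}$ lies in a path component of the open set $\{\Phi(\ff)>\ell-\eps\}$ for each $\eps>0$. Conversely, a Hausdorff limit of nearly optimal paths is a connected subset of $\{\Phi(\ff)\ge T_n(\ff)\}$. The same compactness argument shows that $\theta(\ell)$ is the probability that an unbounded component meets $\Lambda_1$.

For the rest of the section fix $n\ge2$, $\ell\in\R$ and $w>0$. Choose a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,\ell]$, $\chi=1$ on $[\ell+w,\infty)$ and $\chi'\le2/w$. Write $G(h)=\chi(T_n(h))$ and $G=G(\ff)$. Put
\begin{equation}\label{e:p}
\Delta=\theta_n(\ell)-\theta_n(\ell+w)\qquad\text{and}\qquad p=\E\big[\chi'(T_n(\ff))\big]\le 2\Delta/w .
\end{equation}
The quantity $p$ plays the role of a Gaussian perimeter.

\begin{lemma}\label{l:pisier}
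Suppose $\ff=X+Y$, where $X$ and $Y$ are independent continuous centred Gaussian fields. Suppose that $\Var\langle e,X(x)\rangle\le\sigma^2$ for all $x$ and all unit vectors $e\in\R^m$.
\begin{enumerate}
\item If $X'$ is an independent copy of $X$ and $0\le s\le\pi/2$, then
\[
\E\big|G-G(X\cos s+X'\sin s+Y)\big|\le s\sigma p .
\]
\item Suppose $X=\sum_v\eta_v\varphi_v$, with independent standard normal $\eta_v$ and $\sup_x\sum_v|\varphi_v(x)|\le B$. Let $G^{(v)}$ be the value of $G$ after resampling $\eta_v$. Then
\[
\sum_v\E|G-G^{(v)}|\le 2Bp .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta,\eta'$ be independent standard Gaussian vectors in $\R^N$. For a Lipschitz function $H$ on $\R^N$ we have the Maurey--Pisier inequality \cite{pis86}
\begin{equation}\label{e:mp}
\E|H(\eta)-H(\eta\cos s+\eta'\sin s)|\le s\,\E|\nabla H(\eta)| .
\end{equation}
To prove it for smooth $H$, differentiate in $s$ and use that the velocity $-\eta\sin s+\eta'\cos s$ is standard Gaussian and independent of the position. The general case follows by mollifying.

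(1) Expand $X$ on $\Lambda_n$ as an almost surely uniformly convergent series $\sum_j\eta_jh_j$, and let $X_N$ be the sum of the first $N$ terms. For $a\in\R^N$ we have $|\sum_ja_jh_j(x)|\le\sigma|a|$. Hence by \eqref{e:lip}, given $Y$, the variable $T_n(X_N+Y)$ is a $\sigma$-Lipschitz function of $(\eta_1,\dots,\eta_N)$. Now \eqref{e:mp} gives the claim with $X_N$ in place of $X$, and we let $N\to\infty$ using bounded convergence.

(2) Fix a finite set of indices. As a function of the corresponding $\eta_v$, the variable $T_n(\ff)$ is $B$-Lipschitz for the $\ell^\infty$ norm. So $\sum_v|\partial_vT_n|\le B$ almost surely. Applying \eqref{e:mp} in one variable with $s=\pi/2$ gives $\E|G-G^{(v)}|\le2\E[\chi'(T_n)|\partial_vT_n|]$, and we sum over $v$.
\end{proof}

\subsection{A decomposition of the field}
The next lemma is the only place in the proof of Theorem \ref{t:sharp} where the spectral density is used.

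\begin{lemma}\label{l:decomp}
There exist $b,L_0\ge2$, depending only on $d$ and $m$, with the following property. For every $L\ge L_0$ the field can be represented as
\[
\ff=\sum_v\eta_v\varphi_v+g,\qquad v=(y_v,i_v)\in L^{-1}\Z^d\times\{1,\dots,m\}.
\]
Here the $\eta_v$ are independent standard normal variables, $g$ is an independent continuous Gaussian field whose coordinates are independent and have variance at most $\omega(L)$, and the $\varphi_v:\R^d\to\R^m$ are deterministic continuous functions with
\begin{equation}\label{e:tail}
\sup_{x}\sum_{v:\,|y_v-x|\ge r}|\varphi_v(x)|\le\frac{L^b}{1+r}\qquad\text{for all }r\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We treat each coordinate separately. Fix a smooth even probability density $\vartheta$ supported in the open unit ball, and let
\[
\psi=\sqrt{\rho_{2L}}*\big((2L)^d\vartheta(2L\,\cdot)\big).
\]
Suppose $|\xi'-\xi|<1/(2L)$. Then $\rho_{2L}(\xi')\ge\rho_L(\xi)$, and if $\xi$ is a Lebesgue point of $\rho$ then also $\rho_{2L}(\xi')\le\rho(\xi)$. Hence $\rho_L\le\psi^2\le\rho$ almost everywhere. Moreover $\psi$ is even, it is supported in $\{|\xi|\le3L\}$, and $|\partial^\alpha\psi|\le C_\alpha L^{1/2+|\alpha|}$.

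Define the real function $\varphi(x)=(2\pi L)^{-d/2}\int e^{i\xi\cdot x}\psi(\xi)\,d\xi$. The functions $(2\pi L)^{-d/2}e^{i\xi\cdot y}$, $y\in L^{-1}\Z^d$, form an orthonormal basis of $L^2([-\pi L,\pi L]^d)$. So by Parseval's identity
\[
\sum_y\varphi(x-y)\varphi(x'-y)=\int e^{i\xi\cdot(x-x')}\psi(\xi)^2\,d\xi .
\]
Thus $\sum_y\eta_y\varphi(\cdot-y)$ is stationary with spectral density $\psi^2$. Adding an independent field with spectral density $\rho-\psi^2\ge0$ produces a copy of $f$. The added field has variance at most $\omega(L)$, and it has a continuous version because the other two fields do.

Finally, integration by parts gives $|\varphi(x)|\le CL^{C}(1+|x|)^{-d-1}$. This implies \eqref{e:tail} for $\varphi_v=\varphi(\cdot-y_v)e_{i_v}$, where $(e_i)$ is the standard basis of $\R^m$.
\end{proof}

\subsection{Reduction to bounded variables}
Fix $L\ge L_0$ and put $M=L^2$. We realise the variables in Lemma \ref{l:decomp} as
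\begin{equation}\label{e:split}
\eta_v=(1-I_v)\zeta_v+I_v\tau_v ,
\end{equation}
where all the variables on the right-hand side are independent, and:
\begin{itemize}
\item $\zeta_v$ is a standard normal variable conditioned to lie in $[-M,M]$;
\item $\tau_v$ is a standard normal variable conditioned to lie outside $[-M,M]$;
\item $I_v$ is a Bernoulli variable with mean $\P(|\eta_v|>M)\le e^{-M^2/2}$.
\end{itemize}
We call $(g,I,\tau)$ the \emph{environment}. It is independent of $\zeta=(\zeta_v)$. Define
\[
\bar G=\E[G\mid\zeta].
\]

Resampling the environment changes the field by a large amount at a positive density of places. Nevertheless it has little effect on $G$ when $p$ is small.

\begin{lemma}\label{l:bounded}
We have
\[
\E\big[(G-\bar G)^2\big]\le 3\big(\sqrt{\omega(L)}+3/L\big)\,p+24L^2e^{-L^2/4}\,\theta_n(\ell).
\]
\end{lemma}

\begin{proof}
Let $G_1=\E[G\mid\eta]$, let $P_t$ be the Ornstein--Uhlenbeck semigroup in the variables $\eta$, and set $u=P_tG_1$ with $t=L^{-2}$. Since $\bar G$ is the best $L^2$ approximation of $G$ by a function of $\zeta$,
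\begin{equation}\label{e:three}
\E[(G-\bar G)^2]\le3\Big(\E[(G-G_1)^2]+\E[(G_1-u)^2]+\E\big[\Var(u\mid\zeta)\big]\Big).
\end{equation}

The first term in the bracket is half the mean squared change in $G$ on resampling $g$. As $0\le G\le1$, Lemma \ref{l:pisier}(1) with $X=g$ and $s=\pi/2$ bounds it by $\sqrt{\omega(L)}\,p$.

For the second term, define $s$ by $\cos s=e^{-t}$, so that $s\le3/L$. By Jensen's inequality and Lemma \ref{l:pisier}(1) with $X=\sum_v\eta_v\varphi_v$ and $\sigma=1$, this term is at most $3p/L$.

For the third term we apply the Efron--Stein inequality \cite{blm13} to the pairs $(I_v,\tau_v)$, conditionally on $\zeta$. Resampling $(I_v,\tau_v)$ leaves $\eta_v$ unchanged unless the old or the new value of $I_v$ is $1$. On that event the old and new values $\eta_v,\eta_v'$ are distributed as two independent standard normal variables restricted to
\[
A_v=\{\max(|\eta_v|,|\eta_v'|)>M\}.
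\]
Writing $u^{(v)}$ for the value of $u$ when $\eta_v$ is replaced by an independent copy $\eta'_v$, we obtain
\begin{equation}\label{e:es}
\E\big[\Var(u\mid\zeta)\big]\le\frac12\sum_v\E\big[(u-u^{(v)})^2\ind_{A_v}\big].
\end{equation}

Let $h_v$ be the result of applying $P_t$ to $G_1$ in every variable except $\eta_v$. Then $u$ is obtained by applying the one-dimensional semigroup to $h_v$ in the variable $\eta_v$. By Nelson's hypercontractive inequality \cite{jan97}, this semigroup is a contraction from $L^2$ to $L^q$ for $q=1+e^{2t}$. Note that $1-2/q=\tanh t\ge t/2$. Applying H\"older's inequality with the other variables fixed,
\[
\E\big[(u-u^{(v)})^2\ind_{A_v}\big]\le4\,\P(A_v)^{\tanh t}\,\E[\Var_v(h_v)]\le8e^{-L^2/4}\,\E[\Var_v(h_v)],
\]
where $\Var_v$ is the variance in $\eta_v$ alone.

Let $(c_\alpha)$ be the coefficients of $G_1$ in the orthonormal Hermite basis, and let $k(\alpha)$ be the number of $v$ with $\alpha_v>0$. Then
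\[
\sum_v\E[\Var_v(h_v)]=\sum_\alpha c_\alpha^2\sum_{v:\,\alpha_v>0}e^{-2t(|\alpha|-\alpha_v)}
\le\sum_\alpha c_\alpha^2\,k(\alpha)e^{-2t(k(\alpha)-1)}\le\frac2t\,\E[G_1^2].
\]
Since $\E[G_1^2]\le\theta_n(\ell)$, the right-hand side of \eqref{e:es} is at most $8L^2e^{-L^2/4}\theta_n(\ell)$. Substituting the three bounds in \eqref{e:three} completes the proof.
\end{proof}

\section{Proof of sharpness}\label{s:sharp}

\subsection{The OSSS inequality with auxiliary randomness}
We use the two-function form of the inequality in \cite{osss05}. We include the short proof because the role of the auxiliary randomness is important.

Let $\zeta=(\zeta_v)$ be a countable family of independent variables, and let $\mathcal A$ be a random element independent of $\zeta$. An \emph{algorithm} queries distinct coordinates of $\zeta$ one at a time, and stops after a bounded number of queries. Each choice it makes is a function of $\mathcal A$ and of the earlier answers. Let $R_v$ be the probability that $\zeta_v$ is queried, averaged over both $\zeta$ and $\mathcal A$.

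\begin{lemma}\label{l:osss}
Suppose $F\in\{0,1\}$ is determined by $\mathcal A$ and the answers to the queries. Let $H$ be a bounded function of $\zeta$ alone. Then
\[
|\Cov(F,H)|\le\sum_vR_v\,\E|H(\zeta)-H(\zeta^{(v)})| ,
\]
where $\zeta^{(v)}$ is $\zeta$ with its $v$-th coordinate resampled.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_J$ be the queried indices and let $\zeta'$ be an independent copy of $\zeta$. Let $\zeta^j$ be $\zeta$ with the coordinates $v_1,\dots,v_j$ replaced by those of $\zeta'$.

Conditionally on $\mathcal A$ and all the answers, $\zeta^J$ has the law of $\zeta$. Hence $\Cov(F,H)=\E[F(H(\zeta)-H(\zeta^J))]$, and so
\[
|\Cov(F,H)|\le\sum_{j\ge1}\E\big[\ind_{j\le J}\,|H(\zeta^{j-1})-H(\zeta^j)|\big].
\]
The event $\{j\le J,\ v_j=v\}$ is determined by $\mathcal A$ and the first $j-1$ answers. Conditionally on these, on this event, the pair $(\zeta^{j-1},\zeta^j)$ has the law of $(\zeta,\zeta^{(v)})$. Summing over $j$ and $v$ gives the result.
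\end{proof}

\subsection{Decrease of the connection probability}
Set $\theta_0=\theta_1=1$ and
\[
\delta_n(\ell)=\frac1n\sum_{j=0}^n\theta_j(\ell).
\]
Note that $\theta_n(\ell)\le\delta_n(\ell)$, and that both are non-increasing in $\ell$.

\begin{proposition}\label{p:key}
There exist $\kappa,\delta_*\in(0,1/4)$, depending only on $d$ and $m$, such that the following holds with
\[
w(\delta)=38\Big(\sqrt{\omega(\delta^{-\kappa})}+\delta^\kappa\Big).
\]
If $n\ge2$ and $\delta_n(\ell)\le\delta\le\delta_*$, then
\[
\theta_n(\ell+w(\delta))\le\tfrac78\,\theta_n(\ell).
\]
\end{proposition}

\begin{proof}
Let $L=\delta^{-\kappa}$, where $\kappa$ is chosen in Step 3. By decreasing $\delta_*$ we may assume that $L$ exceeds any constant depending on $d$ and $m$. We use the notation of Section \ref{s:stab} with $w=w(\delta)$, and abbreviate $\theta_n=\theta_n(\ell)$.

\smallskip
\textbf{Step 1: a local approximation.} Let $r=L^{b+3}$ and
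\[
\varphi_v^r(x)=\varphi_v(x)\,\min\big\{1,(2-|x-y_v|/r)_+\big\}.
\]
Define
\[
\tilde{\ff}=g+\sum_vI_v\tau_v\varphi_v+\sum_v(1-I_v)\zeta_v\varphi^r_v .
\]
Only the bounded variables have been truncated in space. So \eqref{e:tail} and \eqref{e:split} give the deterministic bound
\[
\sup|\ff-\tilde{\ff}|\le ML^b/r=1/L<w/2 .
\]
Given the environment, $\tilde{\ff}$ is determined on a unit cube by those $\zeta_v$ for which $y_v$ is within distance $2r$ of the cube.

Let $F$ be the indicator of $\{T_n(\tilde{\ff})>\ell+w/2\}$. By \eqref{e:lip}, both $F$ and $G$ lie between the indicators of $\{T_n(\ff)\ge\ell+w\}$ and $\{T_n(\ff)\ge\ell\}$. Since $\theta_n\le1/2$,
\begin{equation}\label{e:covlow}
\Cov(F,G)\ge\theta_n-\Delta-\theta_n^2\ge\theta_n/2-\Delta .
\end{equation}

\smallskip
\textbf{Step 2: the algorithm.} Let $\mathcal A$ consist of the environment and an independent uniform $k\in\{1,\dots,n\}$. Write $\mathcal O=\{\Phi(\tilde{\ff})>\ell+w/2\}$, which is a subset of $\{\Phi(\ff)\ge\ell\}$. To \emph{examine} a closed unit lattice cube in $\Lambda_n$ is to query all $\zeta_v$, not yet queried, with $y_v$ within distance $2r$ of it.

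First examine the cubes which meet $\partial\Lambda_k$. At each later stage, consider the points that can be reached from $\partial\Lambda_k$ by a path in $\mathcal O$ through examined cubes. If one of these points belongs to an unexamined cube of $\Lambda_n$, examine the first such cube in a fixed order. Otherwise stop.

When the algorithm stops, every path in $\mathcal O\cap\Lambda_n$ which meets $\partial\Lambda_k$ lies in the examined cubes. Every path from $\Lambda_1$ to $\partial\Lambda_n$ meets $\partial\Lambda_k$, so $F$ has been determined.

Consider the cube $z+[0,1]^d$ and put $j=\big|\|z\|_\infty-k\big|$. If $j\ge2$, this cube is examined only if $\{\Phi(\ff)\ge\ell\}$ joins $z+\Lambda_1$ to $z+\partial\Lambda_j$. Therefore, given $k$ and \emph{averaging over the environment}, it is examined with probability at most $\theta_j(\ell)$. This bound is trivial for $j\le1$. Each value of $j$ arises from at most two values of $k$, so the cube is examined with probability at most $2\delta$. It follows that
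\begin{equation}\label{e:reveal}
R_v\le Cr^d\delta\qquad\text{for all }v .
\end{equation}

\smallskip
\textbf{Step 3: the influences.} We apply Lemma \ref{l:osss} with $H=\bar G$, which does not depend on the environment. Resampling $\zeta_v$ has no effect on $G$ if $I_v=1$. If $I_v=0$, it replaces $\eta_v$ by an independent normal variable conditioned to lie in $[-M,M]$. Hence, by Jensen's inequality,
\[
\E|\bar G(\zeta)-\bar G(\zeta^{(v)})|\le\frac{\E|G-G^{(v)}|}{\P(|\eta_v|\le M)}\le2\,\E|G-G^{(v)}| .
\]
By Lemma \ref{l:pisier}(2) and \eqref{e:tail}, the sum of these terms is at most $4L^bp$. Put $b'=d(b+3)+b+1$ and choose $\kappa=1/(b'+1)$. Then Lemma \ref{l:osss} and \eqref{e:reveal} give, for large $L$,
\begin{equation}\label{e:covup}
\Cov(F,\bar G)\le L^{b'}\delta\,p=p/L .
\end{equation}

\smallskip
\textbf{Step 4: conclusion.} Since $\E[F^2]\le\theta_n$, the Cauchy--Schwarz inequality and Lemma \ref{l:bounded} give, for large $L$,
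\[
\Cov(F,G-\bar G)\le\frac{\theta_n}8+2\,\E[(G-\bar G)^2]\le\frac{\theta_n}4+\Big(6\sqrt{\omega(L)}+\frac{18}L\Big)p .
\]
Combining this with \eqref{e:covlow} and \eqref{e:covup}, and then using \eqref{e:p} and the definition of $w$,
\[
\frac{\theta_n}4\le\Delta+19\Big(\sqrt{\omega(L)}+\frac1L\Big)p\le2\Delta .
\]
So $\Delta\ge\theta_n/8$, as required.
\end{proof}

\subsection{Iteration over scales}
Since $\delta_n$ is non-increasing in the level, Proposition \ref{p:key} can be applied repeatedly. If $\delta_n(\ell)\le\delta\le\delta_*$, then
\begin{equation}\label{e:iter}
\theta_n(\ell+kw(\delta))\le e^{-k/8}\qquad\text{for all }k\in\N .
\end{equation}
For $0<x\le\delta_*/2$, set $x_j=x^{2^j}$ and
\[
S(x)=\sum_{j\ge0}\big\lceil16\log(1/x_j)\big\rceil\,w(2x_j).
\]
Under Assumption \ref{a:main} we have $w(\delta)\le C(\log(1/\delta))^{-\gamma/2}$. As $\gamma>2$, it follows that
\[
S(x)\le C(\log(1/x))^{1-\gamma/2},
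\]
which tends to zero with $x$. If $f$ is polynomially regular, then $w(\delta)\le C\delta^c$ and $S(x)\le Cx^c$.

\begin{lemma}[Finite-size criterion]\label{l:crit}
If $n_0\ge2$ and $\theta_{n_0}(\ell)\le x\le\delta_*/2$, then
\[
\theta_n(\ell+S(x))\le(n_0/n)^{1/4}\qquad\text{for all }n\ge n_0 .
\]
In particular $\ell_c\le\ell+S(x)$.
\end{lemma}

\begin{proof}
Let $n_{j+1}=\lceil n_j/x_j\rceil$, and let $\ell_j$ be $\ell$ plus the first $j$ terms of the series $S(x)$. We show by induction that $\theta_{n_j}(\ell_j)\le x_j$. This holds for $j=0$. If it holds for $j$, then
\[
\delta_{n_{j+1}}(\ell_j)\le n_j/n_{j+1}+x_j\le2x_j ,
\]
and \eqref{e:iter} gives $\theta_{n_{j+1}}(\ell_{j+1})\le x_j^2=x_{j+1}$.

Since $n_{j+1}\le n_jx_j^{-2}$, we have $n_j\le n_0x_j^{-2}$ for all $j$. So if $n_j\le n<n_{j+1}$, then $n\le n_0x_j^{-4}$, and $\theta_n(\ell+S(x))\le x_j\le(n_0/n)^{1/4}$.
\end{proof}

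\begin{proof}[Proof of Theorem \ref{t:sharp}]
We have $\theta_2(\ell)\le\P(\sup_{\Lambda_1}\Phi(\ff)\ge\ell)$, which tends to zero as $\ell\to\infty$. So $\ell_c<\infty$ by Lemma \ref{l:crit}.

Let $\ell>\ell_c$, and choose $s>0$ with $\ell-2s>\ell_c$. Choose $x$ with $S(x)\le s$, and then $n_0$ with $\theta_{n_0}(\ell-2s)\le x$. By Lemma \ref{l:crit}, $\delta_n(\ell-s)\le n^{-1/5}$ for large $n$. Hence \eqref{e:iter} gives
\[
\theta_n(\ell)\le\exp\Big(-\tfrac18\big\lfloor s/w(n^{-1/5})\big\rfloor\Big).
\]
Both upper bounds in the theorem follow from the estimates on $w$ above.

Let $\ell_c'<\infty$ be the critical level for $-\Phi$. Suppose that $\ell_c<\ell<-\ell_c'$ for some $\ell$. By the decay just proven and a union bound, with probability tending to one neither $\{\Phi(\ff)\ge\ell\}$ nor $\{\Phi(\ff)\le\ell\}$ joins two opposite sides of a given planar square of side $n$. This is impossible for two closed sets which cover the square. Hence $\ell_c\ge-\ell_c'>-\infty$.

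Finally, suppose $f$ is polynomially regular and $\ell<\ell_c$. If $\theta(\ell)<x\le\delta_*/2$, then Lemma \ref{l:crit} gives $\ell_c-\ell\le Cx^c$. This proves the lower bound on $\theta(\ell)$.
\end{proof}

\subsection{Exponential decay}
We now pass from superpolynomial to exponential decay by a coarse-graining argument, in which Gaussian concentration replaces independence.

\begin{proof}[Proof of Theorem \ref{t:exp}]
If $U$ is a union of unit lattice cubes $Q$, write
\[
\|h\|_U^2=\sum_{Q\subset U}\sup_Q|h|^2 .
\]
Let $\mathcal H$ be the Cameron--Martin space of $\ff$. We claim that
\begin{equation}\label{e:cm}
\|h\|_{\R^d}^2\le C_0\|h\|_{\mathcal H}^2\qquad\text{for all }h\in\mathcal H .
\end{equation}
Under the hypothesis on $K$, the matrix $(K(x_Q-x_{Q'}))$ has uniformly bounded absolute row sums for any choice of points $x_Q\in Q$. Its operator norm is therefore bounded, which gives \eqref{e:cm}. Under the hypothesis on $\rho$, the space $\mathcal H$ embeds in the Sobolev space of order $\beta/2>d/2$, and \eqref{e:cm} follows from the Sobolev inequality.

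Fix $\ell_c<\ell_1<\ell_2<\ell$ and put $\eps=\ell_2-\ell_1$. Let $a\ge1$ and $N\ge2$, with $N$ an integer. For $z\in\Z^d$ let $U_z=Nz+\Lambda_{2N}$. Let $A_z$ be the set of continuous $h:U_z\to\R^m$ for which a path in $\{\Phi(h)>\ell_2\}$ joins $Nz+\Lambda_N$ to $\partial U_z$. Define
\[
D_z=\min\Big\{a,\ \inf_{h\in A_z}\|\ff-h\|_{U_z}\Big\}.
\]

Suppose that $D_z<a$. Then there is an $h\in A_z$ such that $|\ff-h|\le\eps$ outside at most $a^2/\eps^2$ unit cubes. On each of these cubes, the $\ell^\infty$ distance to $Nz$ ranges over an interval of length one. So for large $N$ they all avoid some shell of width $cN$ between $Nz+\Lambda_N$ and $\partial U_z$, where $c=c(a,\eps)>0$. The path for $h$ crosses this shell, and it does so inside $\{\Phi(\ff)>\ell_1\}$. By a union bound and Theorem \ref{t:sharp},
\[
\P(D_z<a)\le CN^d\,\theta_{\lfloor cN/2\rfloor}(\ell_1)\to0\qquad\text{as }N\to\infty .
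\]
Hence, given $a$, we can choose $N$ such that $\E[D_z]\ge a/2$.

Let $Z\subset\Z^d$ have $k$ elements. Each unit cube lies in at most $4^d$ of the sets $U_z$. So by \eqref{e:cm} and the Cauchy--Schwarz inequality, $\sum_{z\in Z}D_z$ is Lipschitz along $\mathcal H$ with constant $(4^dC_0k)^{1/2}$. The Gaussian concentration inequality \cite{blm13} then gives
\begin{equation}\label{e:peierls}
\P\big(\ff|_{U_z}\in A_z\text{ for all }z\in Z\big)\le\P\Big(\sum_{z\in Z}D_z=0\Big)\le\exp\Big(-\frac{a^2k}{8\cdot4^dC_0}\Big).
\end{equation}

Consider the set of $z$ for which $Nz+\Lambda_N$ meets $\mathcal C\cup\Lambda_1$. It contains $0$, and it is connected if points at $\ell^\infty$ distance at most $2$ are declared adjacent. Each of its elements with $\|z\|_\infty\ge3$ satisfies $\ff|_{U_z}\in A_z$. If $\mathcal C$ meets at least $n$ unit cubes, this set has at least $k=\lfloor cn/N^d\rfloor$ elements. There are at most $C^k$ connected sets of size $k$ which contain $0$, where $C$ depends only on $d$. Choosing $a$ large, and summing \eqref{e:peierls} over these sets with at most $5^d$ points removed, proves the theorem.
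\end{proof}

\begin{remark}[Lattice fields]
The upper bounds on $\theta_n$, and the lower bound on $\theta$, also hold for stationary Gaussian fields on $\Z^d$ with nearest-neighbour connectivity. In that setting $\rho$ and $\rho_L$ are defined on the torus, and the cut-off $|\xi|\le L$ is omitted. In Lemma \ref{l:decomp} one takes $y_v\in\Z^d$ and lets $\varphi$ be the sequence of Fourier coefficients of $\psi$. The rest of the proof is unchanged, with sites in place of cubes. This applies to the Gaussian free field in $d\ge3$, for which it recovers the subcritical sharpness in \cite{dgrs23,mui24}, and also to its absolute value.
\end{remark}

\section{Analysis of the component count}\label{s:count}

In this section $m=1$, $\Phi(t)=t$, and $f$ is $C^4$-smooth. Assumption \ref{a:main} implies that $\rho_L\not\equiv0$ for large $L$, so the support of the spectral measure contains an open set.

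Let $N_\star(R,\ell;h)$ denote the component count of a function $h$, and let $N_c(R;h)$ be its number of critical points in $\Lambda_R$. We use two facts from \cite{bmm24}. They hold for $R\ge1$ and deterministic $q$ with $\|q\|_{C^4(\R^d)}\le\tau$, with a constant depending on $f$ and $\tau$:
\begin{gather}
\E\big[N_c(R;f+q)^3\big]\le CR^{3d},\label{e:third}\\
\E\big|N_\star(R,\ell;f+q)-N_\star(R,\ell;f)\big|\le CR^d\,\|q\|_{C^1(\Lambda_{R+3})}^{1/2}.\label{e:pert}
\end{gather}
The first is \cite[Theorem 1.6]{bmm24}. The second, which is uniform in $\ell$, follows from that theorem and \cite[Lemmas 2.2 and 2.4]{bmm24} by H\"older's inequality, exactly as in the proof of \cite[Theorem 1.3]{bmm24}.

\begin{proof}[Proof of Theorem \ref{t:count}]
\textbf{(1).} Let $\ell$ range over a compact set on which $|\ell|\ge\ell_*>\ell_c$. All error terms below are uniform over this set. Almost surely $\ell$ is a regular value of $f$.

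We assign to each bounded component a critical point of $f$ in its bounding box, in an injective and translation-equivariant way. For an excursion set component, take the point at which $f$ is largest. A level set component is the outer boundary of exactly one bounded component of $\{f\ne\ell\}$, and we take the point of that component at which $|f-\ell|$ is largest.

Let $\nu$ be the intensity per unit volume of these points, marked by the vector $u\in\R_+^d$ of side lengths of the bounding box. By \eqref{e:third}, $\nu$ is a finite measure on $\R_+^d$. By stationarity,
\begin{equation}\label{e:mean}
\E[N_\star(R,\ell)]=\int\prod_{i=1}^d(2R-u_i)_+\,\nu(du).
\end{equation}

Suppose a component has its point in $\Lambda_1$ and satisfies $r\le\|u\|_\infty<2r$. Its outer boundary is then a connected subset of $\Lambda_{2r+1}$ with diameter at least $r$, and it lies in $\{f\ge\ell_*\}$ or in $\{f\le-\ell_*\}$. Since $-f$ has the law of $f$, for large $r$ such a set exists with probability at most $Cr^d\theta_{\lfloor r/3\rfloor}(\ell_*)$. By H\"older's inequality, \eqref{e:third} and Theorem \ref{t:sharp},
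\[
\nu(r\le\|u\|_\infty<2r)=O(r^{-k})\qquad\text{for every }k .
\]
So removing the positive parts in \eqref{e:mean} changes the integral by $O(R^{-k})$ for every $k$. This proves the claim with $P_\ell(R)=\int\prod_i(2R-u_i)\,\nu(du)$.

\smallskip
\textbf{(2).} The coefficient of $R^d$ in $P_\ell$ is $2^d\mu_\star(\ell)$. Taking a finite difference of order $d$, for every $k$,
\begin{equation}\label{e:diff}
\mu_\star(\ell)=\frac1{2^dd!}\sum_{i=0}^d(-1)^{d-i}\binom di\E[N_\star(R+i,\ell;f)]+O(R^{-k}).
\end{equation}

Let $\vartheta$ be an even Schwartz function with integral one, whose Fourier transform is supported in a ball on which $\rho$ is bounded away from zero. Put $h_R=\vartheta*\ind_{\Lambda_{3R}}$. Then for every $k$,
\[
\|h_R\|_{\mathcal H}^2\le CR^d,\qquad\|h_R\|_{C^4(\R^d)}\le C,\qquad\|h_R-1\|_{C^1(\Lambda_{2R})}=O(R^{-k}).
\]

Fix $\ell_0$ with $|\ell_0|>\ell_c$, and let $s$ range over a small interval around $0$. Let $\Psi_R(s)$ be the main term in \eqref{e:diff} at level $\ell_0$, with $f$ replaced by $f-sh_R$. Since
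\[
N_\star(R,\ell_0;f-sh_R)=N_\star(R,\ell_0+s;f+s(1-h_R)),
\]
the bounds \eqref{e:pert} and \eqref{e:diff} show that, for every $k$,
\begin{equation}\label{e:approx}
\sup_s|\mu_\star(\ell_0+s)-\Psi_R(s)|=O(R^{-k}).
\end{equation}

By the Cameron--Martin formula, $\Psi_R$ is smooth. Each derivative of order $j$ inserts into the expectations a Hermite polynomial of degree $j$ in a standard normal variable, multiplied by $\pm\|h_R\|_{\mathcal H}^j$. The component count is at most the number of critical points, so \eqref{e:third} and the Cauchy--Schwarz inequality give
\[
\sup_s|\Psi_R^{(j)}(s)|\le C_jR^{d+dj/2}.
\]

By \eqref{e:approx}, $\Psi_{2R}-\Psi_R$ is uniformly $O(R^{-k})$ for every $k$, while each of its derivatives is bounded by a power of $R$. The Landau--Kolmogorov interpolation inequality on an interval then shows that each derivative is also $O(R^{-k})$ for every $k$. Summing over dyadic $R$, we find that $\Psi_R$ converges in $C^j$ for every $j$. Its limit is $\mu_\star(\ell_0+\cdot)$.
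\end{proof}

\appendix
\section{Examples of regular spectral densities}\label{s:app}

We verify the examples given after Assumption \ref{a:main}. Since $f$ is $C^1$-smooth,
\[
\int_{|\xi|>r}\rho\le Cr^{-2}.
\]

\emph{Short-range fields.} If $|K(x)|\le C(1+|x|)^{-\beta}$ with $\beta>d$, then $\rho$ is bounded and uniformly H\"older continuous with some exponent $a\in(0,1)$. For large $L$ we have $\rho-\rho_L\le CL^{-a}$ on $\{|\xi|\le L\}$. Splitting the integral at $|\xi|=L^{a/(2d)}$ gives $\omega(L)\le CL^{-c}$.

\emph{Band-limited fields.} For large $L$, the functions $\rho$ and $\rho_L$ differ only within distance $1/L$ of the boundary of the annulus. So $\omega(L)\le C/L$.

\emph{Radially non-increasing densities.} Suppose $\rho(\xi)=\varrho(|\xi|)$ with $\varrho$ non-increasing. Then $\varrho(r)\le Cr^{-d}$, so $\rho>L$ only if $|\xi|\le CL^{-1/d}$. Also, in polar coordinates,
\[
\int\varrho(|\xi|+1/L)\,d\xi\ge(1-L^{-1/2})^{d-1}\int_{|\xi|\ge L^{-1/2}}\rho .
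\]
Together these give
\[
\omega(L)\le\int_{|\xi|\le CL^{-1/d}}\rho+CL^{-1/2}.
\]
So Assumption \ref{a:main} holds if $\int_{|\xi|\le\eps}\rho\le C(\log(1/\eps))^{-\gamma}$ for small $\eps$, and $f$ is polynomially regular if this integral is at most $C\eps^c$. The Cauchy kernel is the mixture
\[
(1+|x|^2)^{-\alpha/2}=\frac1{\Gamma(\alpha/2)}\int_0^\infty e^{-t|x|^2}\,t^{\alpha/2-1}e^{-t}\,dt .
\]
Its spectral density is therefore radially decreasing. Splitting the mixture at $t=\eps$ shows that $\int_{|\xi|\le\eps}\rho\le C(\eps^{\alpha/2}+\eps^{d/2})$.

\begin{thebibliography}{99}

\bibitem{ab87} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{bmm20} D.~Beliaev, M.~McAuley and S.~Muirhead. Smoothness and monotonicity of the excursion set density of planar Gaussian fields. \emph{Electron. J. Probab.} 25 (2020).

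\bibitem{bmm24} D.~Beliaev, M.~McAuley and S.~Muirhead. A central limit theorem for the number of excursion set components of Gaussian fields. \emph{Ann. Probab.} 52 (2024).

\bibitem{blm13} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{dm23} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185 (2023).

\bibitem{dgrs23} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).

\bibitem{drt19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

\bibitem{jan97} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

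\bibitem{led94} M.~Ledoux. Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.} 118 (1994).

\bibitem{mca26} M.~McAuley. Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002 (2026).

\bibitem{men86} M.~V.~Menshikov. Coincidence of critical points in percolation problems. \emph{Dokl. Akad. Nauk SSSR} 288 (1986).

\bibitem{mui24} S.~Muirhead. Percolation of strongly correlated Gaussian fields II. \emph{Ann. Probab.} 52 (2024).

\bibitem{mrv23} S.~Muirhead, A.~Rivera and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} 51 (2023).

\bibitem{ms24} S.~Muirhead and F.~Severo. Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities. \emph{Probab. Math. Phys.} 5 (2024).

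\bibitem{mv20} S.~Muirhead and H.~Vanneuville. The sharp phase transition for level set percolation of smooth planar Gaussian fields. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).

\bibitem{ns16} F.~Nazarov and M.~Sodin. Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. \emph{J. Math. Phys. Anal. Geom.} 12 (2016).

\bibitem{osss05} R.~O'Donnell, M.~Saks, O.~Schramm and R.~A.~Servedio. Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS} (2005).

\bibitem{pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem{rv20} A.~Rivera and H.~Vanneuville. The critical threshold for Bargmann--Fock percolation. \emph{Ann. H. Lebesgue} 3 (2020).

\bibitem{sw19} P.~Sarnak and I.~Wigman. Topologies of nodal sets of random band-limited functions. \emph{Comm. Pure Appl. Math.} 72 (2019).

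\bibitem{sev22} F.~Severo. Sharp phase transition for Gaussian percolation in any dimension. \emph{Ann. H. Lebesgue} 5 (2022).

\end{thebibliography}
\end{document}
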